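\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Roman{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Open Problem}

\newcommand{\fld}{\Bbbk}
\newcommand{\tfld}{\widetilde{\Bbbk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\AR}{\mathcal{A}}
\newcommand{\BR}{\mathcal{B}}
\newcommand{\SR}{\mathcal{S}}
\newcommand{\JR}{\mathcal{J}}
\newcommand{\half}{\tfrac12}

\title[The Lefschetz property for cycles]{The Lefschetz property for cycles: a short proof in characteristic two, and counterexamples in every other characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adiprasito, Papadakis and Petrotou stated that, over any infinite field, the Gorenstein ring of a simplicial cycle has the hard Lefschetz property for a suitable Artinian reduction. We show that this is true exactly when the field has characteristic two. In that case we give a one-page proof, for arbitrary cycles. In every other characteristic, including zero, the statement fails for all Artinian reductions of a six-dimensional $\Z[\half]$-homology sphere.
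\end{abstract}

\maketitle

\section{Introduction}

In \cite{APP}, Adiprasito, Papadakis and Petrotou combined the biased pairings of \cite{AHL} with the characteristic two anisotropy of \cite{PP}. Their main theorem reads as follows, in notation recalled in Section~\ref{sec:basics}.
\begin{quote}
$(\ast)$ For every infinite field $\fld$ and every $(d-1)$-cycle $\mu$ over $\fld$, there are an Artinian reduction and a linear form $\ell$ such that $\ell^{d-2k}\colon\BR^k(\mu)\to\BR^{d-k}(\mu)$ is an isomorphism for all $k\le d/2$.
\end{quote}

The characteristic two argument has since been simplified and extended, by Karu and Xiao \cite{KX} and in \cite{KLS,LS}. Its most recent form rests on the Parseval--Rayleigh identities of \cite{APPlattice}, which Adiprasito, Katz, Oba, Papadakis and Petrotou \cite{AKOPP}, and independently Pochekai \cite{Po}, derive from the action of Frobenius. The other characteristics have not been treated in this way. Karu, Larson and Stapledon \cite{KLS} describe the case of rational homology spheres as announced.

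Our aim was a simple proof of $(\ast)$. \emph{No proof at full strength exists, because $(\ast)$ is false.} We determine the fields over which it holds, and give a short proof for those.

\begin{mthm}\label{mthm:two}
Let $\fld$ be an infinite field of characteristic two, and $\mu$ any $(d-1)$-cycle over $\fld$. For a generic Artinian reduction and a generic linear form $\ell$, the map
\[\BR^k(\mu)\ \xrightarrow{\ \cdot\,\ell^{d-2k}\ }\ \BR^{d-k}(\mu)\]
is an isomorphism for every $k\le d/2$.
\end{mthm}

The closest earlier proof is that of \cite[Sections 3, 4 and 6]{AKOPP}, and we keep its plan: prove a Parseval--Rayleigh identity, read off one coefficient, and halve the exponent of $\ell$. The last two steps are credited there to \cite{KLS,AOPP}. The simplification is that we check the identity directly on facets. This needs no resolutions, canonical modules, Cohen--Macaulay hypothesis, differential operators, suspensions or closed formula for the degree map. Taking the square root of $\mu$ handles cycles that are not defined over $\F_2$.

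\begin{mthm}\label{mthm:false}
There is a six-dimensional simplicial $\Z[\half]$-homology sphere $X$ with the following property. Let $\fld$ be any field of characteristic other than two, and $\mu$ the fundamental cycle of $X$ over $\fld$. For every Artinian reduction and every linear form $\ell$, the map
\[\BR^3(\mu)\ \xrightarrow{\ \cdot\,\ell\ }\ \BR^{4}(\mu)\]
is not surjective.
\end{mthm}

Here $d=7$ and $k=3$, so this contradicts $(\ast)$. Over these fields $X$ is a connected orientable pseudomanifold and is doubly Cohen--Macaulay. Hence the Lefschetz corollaries drawn in \cite{APP} for those two classes fail as well, as does the hard Lefschetz theorem for rational homology spheres. The $g$-theorem for simplicial spheres is not affected; see Corollary~\ref{cor:zero}.

Theorem~\ref{mthm:false} comes from a topological statement.

\begin{mthm}\label{mthm:embed}
Let $k\ge3$ be odd. Every $k$-dimensional simplicial complex is a subcomplex of a $2k$-dimensional simplicial $\Z[\half]$-homology sphere.
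\end{mthm}

The proof has two ingredients:
\begin{itemize}
\item[$\circ$] The van Kampen obstruction to embedding a $k$-complex in $\R^{2k}$ is killed by~$2$.
\item[$\circ$] A $\Z[\half]$-homology manifold can have singular points at which intersection numbers are half-integers. Placed at the vertices of the complex, such points absorb the obstruction.
\end{itemize}
The first is classical. So is the embedding theorem we use, which we take in the setting of Pat\'ak and Tancer \cite{PT}. That the Lefschetz property excludes the van Kampen--Flores complex is an observation going back to Kalai and Sarkaria; see \cite{Kalai,AHL}. We have not found Theorems~\ref{mthm:false} and~\ref{mthm:embed} in the literature.

\section{Basic Notions}\label{sec:basics}

All complexes are finite. Let $\mu=\sum\mu_F F$ be a nonzero $(d-1)$-cycle over $\fld$. Let $\Delta$ be its support, with vertices $1,\dots,n$ and facets oriented by this order. Put $\SR=\fld[x_1,\dots,x_n]$ and $x_G=\prod_{v\in G}x_v$, and let $I_\Delta$ be generated by the $x_G$ with $G\notin\Delta$. Superscripts denote graded pieces. Consider linear forms
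\[\theta_i=\sum_v a_{iv}x_v\quad(0\le i\le d),\qquad \ell=\theta_0,\]
and for a facet $F$ put $[F]=\det(a_{iv})_{1\le i\le d,\,v\in F}$. The forms $\theta_1,\dots,\theta_d$ are a system of parameters of $\SR/I_\Delta$ exactly when no $[F]$ vanishes \cite[Lemma III.2.4]{Stanley}. In that case
\[\AR=\SR/(I_\Delta+(\theta_1,\dots,\theta_d))\]
is an \textbf{Artinian reduction}. The cycle defines the \textbf{degree map}, the linear functional on $\AR^d$ with
\[\deg_\mu(x_F)=\mu_F/[F];\]
see \cite{Lee,TW} and \cite[Section 2]{APP}. We also regard it as a functional on $\SR^d$. Let $\JR_\mu$ be the homogeneous ideal with
\[\JR_\mu^j=\{u\in\SR^j:\ \deg_\mu(u\,\SR^{d-j})=0\},\]
and set $\BR(\mu)=\SR/\JR_\mu$. By construction $\BR^j(\mu)$ and $\BR^{d-j}(\mu)$ are dual.

\begin{lem}[cf.\ \cite{Lee}]\label{lem:span}
In $\AR^d$, every monomial is a combination of the facet monomials $x_F$, with coefficients given by fixed elements of $\Z[a_{iv},[F]^{-1}]$.
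\end{lem}

\begin{proof}
Suppose that the monomial is supported in a facet $F$ and divisible by $x_v^2$. By Cramer's rule, $x_v$ equals in $\AR$ a combination of the $x_w$ with $w\notin F$. Substituting this for one factor $x_v$ gives monomials of larger support. Repeat.
\end{proof}

\textbf{Generic coefficients.} Let $\tfld=\overline{\fld}(a_{iv})$, where $\overline\fld$ is the algebraic closure and the $a_{iv}$ are indeterminates.

\begin{lem}\label{lem:special}
Let $\fld$ be infinite. If the hard Lefschetz property holds over $\tfld$, then it holds for all $(a_{iv})$ in a nonempty Zariski open subset of $\fld^{(d+1)n}$.
\end{lem}

\begin{proof}
Consider the matrices
\[Q_k=\big(\deg_\mu(mm'\ell^{d-2k})\big),\qquad D_k=\big(\deg_\mu(mm'')\big),\]
where $m,m'$ run over the monomials of degree $k$ and $m''$ over those of degree $d-k$. By Lemma~\ref{lem:span}, their entries are regular wherever no $[F]$ vanishes. The rank of $Q_k$ is that of the Lefschetz map, and the rank of $D_k$ is $\dim\BR^k(\mu)$. Over $\tfld$ both equal some $r$. At a point where an $r\times r$ minor of $Q_k$ is nonzero, we have $r\le\operatorname{rk}Q_k\le\operatorname{rk}D_k\le r$.
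\end{proof}

\textbf{Homology spheres.} Let $R$ be $\Z[\half]$ or a field. A complex is an \textbf{$R$-homology $N$-sphere} if the link of every face $G$, including $\emptyset$, has the $R$-homology of $S^{N-|G|}$. Equivalently, its underlying space has the $R$-homology of $S^N$ and, at every point, the local $R$-homology of $\R^N$.

A $\Z[\half]$-homology sphere is a homology sphere over every field of characteristic other than two. The face ring of a $\fld$-homology sphere is Gorenstein \cite[Theorem II.5.1]{Stanley}. For its fundamental cycle $\mu$ and \emph{every} Artinian reduction we therefore have $\BR(\mu)=\AR$, and $\dim\AR^j$ is the $h$-number $h_j$.

\section{Application: Homology spheres}

We draw the consequences of Theorems~\ref{mthm:two} and~\ref{mthm:embed} first, and prove these two theorems in Sections~\ref{sec:two} and~\ref{sec:embed}.

\subsection{Failure of the Lefschetz property}

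\begin{proof}[Proof of Theorem~\ref{mthm:false}]
By Theorem~\ref{mthm:embed}, there is a $\Z[\half]$-homology $6$-sphere $X$ with a set $W$ of nine vertices, any four of which form a face. Fix an Artinian reduction and a form $\ell$. The eight linear forms $\theta_1,\dots,\theta_7,\ell$ have a common zero $p\neq0$ whose coordinates outside $W$ vanish.

Evaluate quartics at $p$. A monomial of degree four in $I_X$ involves a vertex outside $W$, so it vanishes at $p$. Evaluation is thus a functional on $\AR^4=\BR^4(\mu)$ that kills $\ell\AR^3$. It is nonzero, because $p_v^4\ne0$ for some $v$.
\end{proof}

The argument for general characteristic in \cite[Section 6.2]{APP} aims to show that, in a suspension, the Poincar\'e pairing is nondegenerate on the ideal of an apex. That assertion fails, and so does the anisotropy conjectured in \cite[Section 7]{APP}.

\begin{cor}
Let $\Sigma$ be the suspension of this $X$, with apices $\mathbf n$ and $\mathbf s$, and let $\operatorname{char}\fld\ne2$. Every Artinian reduction $\AR$ of $\Sigma$ contains a nonzero $u\in(x_{\mathbf n})$ of degree four with $ux_{\mathbf n}=0$. In particular $u^2=0$.
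\end{cor}

\begin{proof}
There are now eight parameters, and they again have a common zero $p\ne0$ supported in $W$. By duality, evaluation at $p$ is the functional $\deg(u\,\cdot)$ on $\AR^4$ for some nonzero $u\in\AR^4$. It kills the multiples of $x_{\mathbf n}$ and $x_{\mathbf s}$, so $ux_{\mathbf n}=ux_{\mathbf s}=0$.

The ring $\AR/(x_{\mathbf n})$ is an Artinian reduction of the cone over $X$, so it is Gorenstein with socle in degree seven. Its quotient $\AR/\operatorname{ann}(x_{\mathbf s})$ is nonzero in that degree. Hence $\operatorname{ann}(x_{\mathbf s})=(x_{\mathbf n})$, and $u\in(x_{\mathbf n})$.
\end{proof}

\subsection{What survives in characteristic zero}

The following is known; see \cite{KX}.

\begin{cor}\label{cor:zero}
An $\F_2$-homology sphere, and in particular any triangulated sphere, has the generic hard Lefschetz property over every field of characteristic zero.
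\end{cor}

\begin{proof}
By universal coefficients it is also a $\Q$-homology sphere. Its fundamental cycle has coefficients $\pm1$, and $\dim\BR^k=h_k$ in both characteristics. The matrix $Q_k$ has entries in $\Z[a_{iv},[F]^{-1}]$. By Theorem~\ref{mthm:two}, one of its minors of size $h_k$ is nonzero modulo two, and hence nonzero.
\end{proof}

\section{Proving the Lefschetz property in characteristic two}\label{sec:two}

Let $\fld$ have characteristic two. By Lemma~\ref{lem:special} we may work over $\tfld$. Since square roots are additive, $\nu=\sum\sqrt{\mu_F}\,F$ is a cycle with the same support as $\mu$.

\subsection{An identity for the degree}

Define a $\tfld$-linear map $\Psi\colon\SR^{2d}\to\tfld$ on monomials: put $\Psi(m^2)=\deg_\nu(m)^2$, and put $\Psi=0$ on monomials that are not squares. Squaring is additive, so for a form $u$ and a monomial $h$ with $u^2h\in\SR^{2d}$ we have
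\begin{equation}\label{eq:psi}
\Psi(u^2h)=\begin{cases}\deg_\nu(um)^2&\text{if $h=m^2$ for a monomial $m$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}[Parseval--Rayleigh identity]\label{lem:PR}
For $f\in\SR^d$ we have $\deg_\mu(f)=\Psi(\theta_1\cdots\theta_d\,f)$.
\end{lem}

\begin{proof}
The right side vanishes if $\theta_i$ divides $f$ for some $i\ge1$, by \eqref{eq:psi} with $u=\theta_i$. It vanishes on $I_\Delta$, because $m^2\in I_\Delta$ implies $m\in I_\Delta$. So it is a functional on $\AR^d$, and by Lemma~\ref{lem:span} it suffices to take $f=x_F$.

The only monomial of degree $d$ whose product with $x_F$ is a square is $x_F$. Its coefficient in $\theta_1\cdots\theta_d$ is a permanent, which in characteristic two equals $[F]$. The right side is therefore $[F]\,(\nu_F/[F])^2=\mu_F/[F]$.
\end{proof}

\subsection{Anisotropy and the Lefschetz isomorphism}

\begin{prp}\label{prp:aniso}
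Let $\varepsilon\in\{0,1\}$ and $u\in\SR^j$, with $2j+\varepsilon\le d$. If $u^2\ell^\varepsilon\in\JR_\mu$, then $u\in\JR_\mu$.
\end{prp}

\begin{proof}
Let $m$ be any monomial of degree $d-j$, and let $g$ be a monomial of degree $d-2j-\varepsilon$ dividing $m^2$. Expanding $\ell^\varepsilon\theta_1\cdots\theta_d$ in Lemma~\ref{lem:PR} gives
\[0=\deg_\mu(u^2\ell^\varepsilon g)=\sum_w\Big(\prod_i a_{i,w(i)}\Big)\,\Psi\Big(u^2g\prod_i x_{w(i)}\Big),\]
where $w$ runs over the maps $\{1-\varepsilon,\dots,d\}\to\{1,\dots,n\}$. By \eqref{eq:psi}, each value of $\Psi$ here is a square in $\tfld$. The coefficients are distinct squarefree monomials in the indeterminates, so they are linearly independent over the subfield of squares. Hence every term vanishes.

The monomial $m^2/g$ has degree $d+\varepsilon$, so it equals $\prod_i x_{w(i)}$ for some $w$. That term gives $\deg_\nu(um)=0$. As $m$ was arbitrary, $u\in\JR_\nu$.

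It remains to see that $\JR_\nu^j=\JR_\mu^j$. What we have just shown, with $\varepsilon=0$, gives $\JR_\mu^j\subseteq\JR_\nu^j$. Consider the automorphism of $\tfld$ that squares the elements of $\overline\fld$ and fixes the $a_{iv}$. By Lemma~\ref{lem:span}, it takes the matrix $D_j$ of $\nu$ to that of $\mu$. So the two spaces have the same dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:two}]
By duality it suffices to prove injectivity. Suppose that a nonzero $u\in\BR^k(\mu)$ is killed by $\ell^{d-2k}$. Take the least $e$ with $u\ell^e=0$, so that $1\le e\le d-2k$, and write $e=2r+\varepsilon$ with $\varepsilon\in\{0,1\}$. Then $(u\ell^r)^2\ell^\varepsilon=0$ and $2(k+r)+\varepsilon\le d$. Proposition~\ref{prp:aniso} gives $u\ell^r=0$, although $r<e$.
\end{proof}

The case $\varepsilon=0$ of Proposition~\ref{prp:aniso} is the anisotropy theorem of \cite{APP}.

\section{Constructing the homology spheres}\label{sec:embed}

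Fix an odd $k\ge3$ and put $R=\Z[\half]$. To prove Theorem~\ref{mthm:embed}, we may assume that the given complex $K$ is the $k$-skeleton of a simplex. We embed $K$ in a manifold, collapse the middle homology of that manifold into the vertices of $K$, and then repair the triangulation.

\subsection{The van Kampen obstruction}

Let $\Gamma$ be a $k$-complex. We use integral chains and cochains, and write $\sigma^*$ for the cochain dual to an oriented $k$-face $\sigma$. Two $k$-cochains define an alternating form on $C_k(\Gamma)$ by
\[(\alpha\wedge\beta)(x,y)=\alpha(x)\beta(y)-\alpha(y)\beta(x).\]
Call an integral alternating form
\begin{itemize}
\item[$\circ$] \textbf{local} if it is a sum of forms $\sigma^*\wedge\tau^*$ with $\sigma\cap\tau\ne\emptyset$, that is, if it vanishes on all pairs of disjoint faces;
\item[$\circ$] \textbf{exact} if it is a sum of forms $\delta\eta\wedge\alpha$ with $\eta\in C^{k-1}(\Gamma)$ and $\alpha\in C^k(\Gamma)$;
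\item[$\circ$] \textbf{negligible} if it is the sum of a local form and an exact form.
\end{itemize}

Let $f$ be a PL map in general position from $\Gamma$ to an oriented $2k$-manifold. Let $c_f(\sigma,\tau)$ be the intersection number of $f(\sigma)$ and $f(\tau)$ if the $k$-faces $\sigma$ and $\tau$ are disjoint, and zero otherwise. This form is alternating because $k$ is odd.

Its class modulo negligible forms is the \textbf{van Kampen obstruction} of $f$. Indeed, working modulo local forms restricts us to the deleted product of $\Gamma$, and there the exact forms are the equivariant coboundaries, or finger moves. We use the following classical theorem.

\begin{thm}\label{thm:vK}\leavevmode
\begin{enumerate}
\item If $f,f'\colon\Gamma\to\R^{2k}$ are in general position, then $c_f-c_{f'}$ is negligible.
\item Let $\Gamma$ be connected, let $Y$ be a closed, oriented, $(k-1)$-connected $2k$-manifold, and let $f\colon\Gamma\to Y$ be in general position. If $c_f$ is negligible, then $f$ is homotopic to a PL embedding.
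\end{enumerate}
\end{thm}

For Euclidean space this is due to van Kampen, Shapiro and Wu; see \cite[Section 2]{FKT}. For manifolds, part (2) is due to Harris \cite{Harris} and Johnson \cite{Johnson}; see \cite[Section 5]{PT} for the PL proof in this setting. The homotopy consists of finger moves and Whitney-type moves, and this is where $k\ge3$ is needed.

\begin{lem}\label{lem:exact}
Exact forms vanish on pairs of cycles. If $H_{k-1}(\Gamma;\Z)=0$, then every integral alternating form that vanishes on pairs of cycles is exact.
\end{lem}

\begin{proof}
The first claim is clear. For the second, extend a basis of the group of cycles $Z_k(\Gamma)$ to a basis of $C_k(\Gamma)$. Expanded in the dual basis, the form is a sum of terms $\alpha\wedge\beta$ in which $\alpha$ vanishes on cycles. By universal coefficients, such an $\alpha$ is a coboundary.
\end{proof}

\subsection{Halving the obstruction}

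\begin{prp}\label{prp:Y}
There are a closed, oriented, $(k-1)$-connected PL $2k$-manifold $Y$, a PL embedding $K\subset Y$, and pairwise disjoint subpolyhedra $P_v\subset Y$, one for each vertex $v$ of $K$, such that:
\begin{enumerate}
\item $P_v$ is a wedge of $k$-spheres, possibly a point, and $P_v\cap K=\{v\}$;
\item the intersection form on $H_k(P_v;\Z)$ is a direct sum of blocks $\left(\begin{smallmatrix}0&2\\-2&0\end{smallmatrix}\right)$;
\item the map $\bigoplus_vH_k(P_v;R)\to H_k(Y;R)$ is an isomorphism.
\end{enumerate}
\end{prp}

\begin{proof}
\textbf{Step 1. Attaching spheres.} Take a generic facewise linear map $f_0\colon K\to\R^{2k}$, and put $c=c_{f_0}$. Composing $f_0$ with a reflection turns $c$ into $-c$, so $-2c$ is negligible by Theorem~\ref{thm:vK}(1). Its exact part vanishes on cycles. Hence there are oriented $k$-faces $\sigma_i,\tau_i$, with repetitions allowed, and vertices $v_i\in\sigma_i\cap\tau_i$ such that
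\begin{equation}\label{eq:two}
-2c=\sum_{i=1}^m\sigma_i^*\wedge\tau_i^*\qquad\text{on pairs of cycles.}
\end{equation}

For each $i$, wedge onto $K$ at $v_i$ two new copies $S_i,S_i'$ of the boundary of a $(k+1)$-simplex. Call the resulting complex $\Gamma$, and note that $H_{k-1}(\Gamma;\Z)=0$. Choose oriented facets $s_i$ of $S_i$ and $t_i$ of $S_i'$ that contain $v_i$, and orient the spheres accordingly.

Extend $f_0$ to $\Gamma$ by sending the new spheres to the boundaries of small thin simplices, which meet $f_0(K)$ and each other only at their points of attachment. This creates no intersections between disjoint faces. So the new form $c_{f_0}$ is $c$ extended by zero, and we still call it $c$. Since the part in $K$ of a cycle of $\Gamma$ is a cycle, \eqref{eq:two} holds on $Z_k(\Gamma)$.

\smallskip
\textbf{Step 2. A unimodular lattice.} Let $L_0$ be the lattice with basis $e_1,e_1',\dots,e_m,e_m'$. Give $L_0\otimes\Q$ the alternating form $\omega$ with $\omega(e_i,e_i')=2$ and with distinct indices orthogonal. Define $g\colon C_k(\Gamma)\to\half L_0$ by
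\[g(x)=\sum_i\big(\half\sigma_i^*+s_i^*\big)(x)\,e_i+\sum_i\big(\half\tau_i^*+t_i^*\big)(x)\,e_i'.\]
Then $g(S_i)=e_i$ and $g(S_i')=e_i'$, and
\[g^*\omega=\half\sum_i\sigma_i^*\wedge\tau_i^*+\lambda,\qquad
\lambda=\sum_i\big(\sigma_i^*\wedge t_i^*+s_i^*\wedge\tau_i^*+2\,s_i^*\wedge t_i^*\big).\]
The form $\lambda$ is integral. It is local, because $\sigma_i,\tau_i,s_i,t_i$ all contain $v_i$. By \eqref{eq:two},
\begin{equation}\label{eq:cancel}
g^*\omega=\lambda-c\qquad\text{on pairs of cycles.}
\end{equation}
In particular $\omega$ is integral on $L_1=g(Z_k(\Gamma))$, and $L_0\subseteq L_1\subseteq\half L_0$.

Modulo $\Z$, the form $\omega$ induces a nondegenerate alternating pairing on $\half L_0/L_0\cong\F_2^{2m}$, for which $L_1/L_0$ is isotropic. Extend $L_1/L_0$ to a Lagrangian subspace $L/L_0$. Then $\omega$ is integral on $L$. Since $[L:L_0]=2^m$, its determinant on $L$ is $4^m/(2^m)^2=1$. So $(L,\omega)$ has a symplectic basis, and we may identify it with $H_k(Y;\Z)$ and its intersection form, where $Y$ is the connected sum of $m$ copies of $S^k\times S^k$.

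\smallskip
\textbf{Step 3. The embedding.} As $Z_k(\Gamma)$ is a direct summand of $C_k(\Gamma)$, there is a homomorphism $h\colon C_k(\Gamma)\to L$ that agrees with $g$ on cycles. Regard $f_0$ as a map into an oriented ball in $Y$. By the Hurewicz theorem, each class $h(\sigma)$ is represented by a map $S^k\to Y$ that misses this ball. Put these maps in general position, and join each $f_0(\sigma)$ to its sphere by a thin tube that avoids everything else. This standard construction \cite[Section 5]{PT} gives a map $f\colon\Gamma\to Y$ that induces $g$ on $H_k(\Gamma)=Z_k(\Gamma)$ and satisfies
\[c_f(\sigma,\tau)=c(\sigma,\tau)+\omega(h\sigma,h\tau)\qquad\text{for disjoint }\sigma,\tau.\]

Thus $c_f$ differs from the integral form $c+h^*\omega-\lambda$ by a local form. By \eqref{eq:cancel}, $c+h^*\omega-\lambda$ vanishes on pairs of cycles, so it is exact by Lemma~\ref{lem:exact}. Hence $c_f$ is negligible, and $f$ is homotopic to a PL embedding by Theorem~\ref{thm:vK}(2).

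Let $P_v$ be the image, under this embedding, of $v$ together with the spheres attached at $v$. Then (1) holds. The embedded spheres represent the classes $e_i$ and $e_i'$, which gives (2). They span $L_0$, whose index in $L$ is a power of two, which gives (3).
\end{proof}

\subsection{Collapsing the spheres}

\begin{lem}\label{lem:collapse}
Some $R$-homology $2k$-sphere $T$ contains a subdivision of $K$ as a subcomplex.
\end{lem}

\begin{proof}
Triangulate $Y$ so that $K$ and the $P_v$ underlie subcomplexes. Let $N_v$ be the simplicial neighbourhood of $P_v$ in the second barycentric subdivision. The $N_v$ are disjoint regular neighbourhoods \cite[Chapter 3]{RS}, and $N_v\cap K$ is the cone with apex $v$ over $\partial N_v\cap K$. Obtain $T$ by replacing each $N_v$ with the cone $v*\partial N_v$. Then $T$ still contains a subdivision of $K$.

Take coefficients in $R$. The homology of $N_v\simeq P_v$ lies in degrees $0$ and $k$. By Lefschetz duality, that of $(N_v,\partial N_v)$ lies in degrees $k$ and $2k$. The map $H_k(N_v)\to H_k(N_v,\partial N_v)$ is given by the intersection form, so it is invertible by Proposition~\ref{prp:Y}(2). The exact sequence of the pair now shows that $\partial N_v$ has the homology of $S^{2k-1}$. So $T$ has the local homology of $\R^{2k}$ at the apices, and it is a manifold elsewhere.

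Up to homotopy, $T$ is obtained from $Y$ by coning off each $P_v$, that is, by attaching a $(k+1)$-cell along each of the wedged spheres. By Proposition~\ref{prp:Y}(3), these spheres form a basis of $H_k(Y;R)$. Hence $T$ has the $R$-homology of $S^{2k}$.
\end{proof}

\subsection{Undoing the subdivision}

The next lemma completes the proof of Theorem~\ref{mthm:embed}. Its last step is the argument of Wilder's monotone mapping theorem \cite{Wilder}.

\begin{lem}
If an $R$-homology $N$-sphere $T$ contains a subdivision $K_0$ of a complex $K$, then some $R$-homology $N$-sphere $X$ contains $K$ itself as a subcomplex.
\end{lem}

\begin{proof}
Subdivide $T$ barycentrically. Then $K_0$ becomes an induced subcomplex $K_1$. We construct a simplicial quotient of a further subdivision that maps $K_1$ onto $K$ and has acyclic fibres.

\smallskip
\textbf{Step 1. The map on $K_1$.} Order the vertices of $K$. For a point $x\in|K|$, let $\operatorname{top}(x)$ be the largest vertex of the smallest face of $K$ containing $x$. Applied to the vertices of $K_1$, this defines a simplicial map $q\colon K_1\to K$.

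For a nonempty face $\sigma$ of $K$, put $U_\sigma=\{x:\operatorname{top}(x)\in\sigma\}$. Shrinking to zero the barycentric coordinates outside $\sigma$ deformation retracts $U_\sigma$ onto $\sigma$. The set $U_\sigma$ is also a union of open simplices of $K_0$. It therefore deformation retracts onto the subcomplex of $K_1$ induced on their barycentres, by shrinking the coordinates of the other barycentres. That subcomplex is $q^{-1}(\sigma)$. So the preimage of every closed face is contractible.

By Mayer--Vietoris, $q^{-1}(\partial\sigma)\to\partial\sigma$ is then a homology isomorphism. Since $q$ is simplicial, the preimage of the interior of $\sigma$ is a product of that interior with a fibre $\Phi$. Hence
\[H^j(\Phi)\cong H^{j+\dim\sigma}(q^{-1}\sigma,q^{-1}\partial\sigma)\cong H^{j+\dim\sigma}(\sigma,\partial\sigma),\]
and all fibres of $q$ are nonempty and acyclic.

\smallskip
\textbf{Step 2. Extending the map.} Subdivide $T$ stellarly at every simplex $\rho\notin K_1$, in order of decreasing dimension, with new vertex $\hat\rho$. The simplices of the resulting complex $T'$ are those of $K_1$ and the sets
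\[t\cup\{\hat\rho_1,\dots,\hat\rho_r\},\qquad \rho_1\subsetneq\dots\subsetneq\rho_r\text{ not in }K_1,\quad t\subseteq t(\rho_1).\]
Here $t(\rho)$ is the set of vertices of $\rho$ that lie in $K_1$. It is a possibly empty simplex of $K_1$, because $K_1$ is induced.

Extend $q$ by the identity on the new vertices, and let $X$ be the complex of all images of simplices of $T'$. It contains $K$. The fibres of $q\colon T'\to X$ over points of $K$ are those of Step~1. Any other point of $X$ involves some new vertices $\hat\rho_1,\dots,\hat\rho_r$. Its fibre lies in the single simplex $t(\rho_1)\cup\{\hat\rho_1,\dots,\hat\rho_r\}$, on which $q$ is affine, so the fibre is convex. Thus all fibres are acyclic.

\smallskip
\textbf{Step 3. Homology.} By the Vietoris--Begle theorem, $q$ is a homology isomorphism, both over $X$ and over $X\setminus y$ for every point $y$. So $X$ has the $R$-homology of $S^N$. Alexander duality in the homology sphere $T'$ gives
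\[H_j(X,X\setminus y;R)\cong H_j(T',T'\setminus q^{-1}y;R)\cong H^{N-j}(q^{-1}y;R);\]
see \cite{Bredon} for both theorems. The last group is $R$ for $j=N$ and zero otherwise.
\end{proof}

\section{Open problems}

By Theorem~\ref{mthm:two}, our examples are not $\F_2$-homology spheres. They therefore do not decide the following question.

\begin{prb}
Does every triangulated sphere have the generic hard Lefschetz property in every odd characteristic?
\end{prb}

We have also not controlled the face numbers of $X$, nor tried to lower its dimension.

\begin{prb}
Is the $g$-vector of every $\Q$-homology sphere an $M$-vector? Is there a four-dimensional $\Q$-homology sphere that contains the $2$-skeleton of the $6$-simplex?
\end{prb}

\end{document}
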